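\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\CP{\mathbb{CP}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\Ss{\mathcal{S}}
\newcommand\Hev{H^{\mathrm{ev}}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Complete intersections without symplectic circle actions]{Complete intersections which do not admit symplectic circle actions}
\author{Claude}
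\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smooth complete intersections in projective space admit a circle action preserving the Fubini--Study form. Earlier work of Dessai--Wiemeler and of Lindsay deals with complex dimension three, or with restricted fixed point sets. We show that in every complex dimension $n\geq 2$, and with no hypothesis on the fixed points, the only examples are projective spaces and quadrics. We also show that if a closed monotone symplectic $2n$-manifold has a Hamiltonian circle action and its minimal Chern number $r$ is neither $n$ nor $n+1$, then $\sum_{i\equiv j \bmod r}b_{2i}\geq 2$ for every $j$. The proofs compare two computations of the equivariant Seidel map of the action, one from the quantum differential equation and one from an extremal fixed component.
\end{abstract}

\subjclass[2020]{Primary 53D20; Secondary 53D45, 14M10, 57S15}
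\keywords{Hamiltonian circle actions, complete intersections, Seidel morphism, quantum differential equation}

\maketitle

\section{Introduction}

Let $X\subset \CP^{n+m}$ be a smooth complete intersection of complex dimension $n\geq 2$ and multidegree $(d_1,\dots,d_m)$, where $m\geq 0$ and all $d_i\geq 2$. Let $\omega$ be the restriction of the Fubini--Study form. By Moser's theorem, the symplectic manifold $(X,\omega)$ depends only on $n$ and on the multidegree. It is classical that $X$ has no nonzero holomorphic vector field unless it is a projective space or a quadric (see \cite{MM} for hypersurfaces and \cite{Ben} in general). The group $\Symp(X,\omega)$, however, is infinite dimensional, and a circle in it has no reason to preserve an integrable complex structure. This leads to the following problem.

\begin{question}\label{Q}
For which complete intersections does $\Symp(X,\omega)$ contain a circle?
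\end{question}

If $X$ is not Fano there is no such circle, by an observation of K.~Ono \cite{Ono}. For $n=2$ the answer can be read from Y.~Karshon's classification \cite{Kar}. For $n=3$, A.~Dessai and M.~Wiemeler \cite{DW} proved that only $\CP^3$ and the quadric admit a smooth circle action. In higher dimensions the problem was taken up by N.~Lindsay, who allows any symplectic form but restricts the dimension and the fixed point set.

\begin{theorem}[\cite{Lin}]\label{Lindsay}
Let $M$ be a closed symplectic manifold diffeomorphic to a complete intersection whose complex dimension is divisible by $4$. Suppose that $M$ has a Hamiltonian circle action in which every fixed component is a point or has real dimension $2$ modulo $4$. Then $M$ is diffeomorphic to a projective space, a quadric or an intersection of two quadrics.
\end{theorem}

As far as we know, Question~\ref{Q} has remained open in general dimension even for cubic hypersurfaces and for intersections of two quadrics. Our main result answers it completely.

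\begin{theorem}\label{main}
A smooth complete intersection $(X,\omega)$ of complex dimension $n\geq 2$ admits a nontrivial symplectic circle action if and only if it is a projective space or a quadric. In all other cases every compact Lie subgroup of $\Symp(X,\omega)$ is finite.
\end{theorem}

The obstruction that we find is not special to complete intersections. We call a closed connected symplectic manifold \emph{monotone} if $c_1$ is a positive multiple of $[\omega]$ in real cohomology.

\begin{theorem}\label{main2}
Let $(M,\omega)$ be a monotone symplectic manifold of dimension $2n$ with a nontrivial Hamiltonian circle action. Suppose that its minimal Chern number $r$ is neither $n$ nor $n+1$. Then quantum multiplication by $c_1$ on the even cohomology has at least $2r$ nonzero eigenvalues, counted with multiplicity, and
\[
\sum_{i\equiv j \bmod r} b_{2i}(M)\geq 2\qquad\text{for every } j\in\Z .
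\]
\end{theorem}

\begin{remark}
The inequality is an equality for every $j$ in the cases of the quintic del Pezzo threefold, the adjoint variety of $G_2$ and the Grassmannian $Gr(2,5)$. For these manifolds $(n,r)$ is $(3,2)$, $(5,3)$ and $(6,5)$, respectively.
\end{remark}

The inequality can be applied without knowing any Gromov--Witten invariant. We give two instances. The first concerns manifolds with minimal even Betti numbers, whose study was begun by S.~Tolman \cite{Tol}. The second shows that, for actions with isolated fixed points and $n>4$, the last case of Theorem~\ref{Lindsay} does not occur.

\begin{corollary}\label{cor}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$ with a nontrivial Hamiltonian circle action.
\begin{enumerate}
\item If $b_{2i}(M)=1$ for $0\leq i\leq n$, then the minimal Chern number is $n+1$, or $n$, or at most $(n+1)/2$.
\item If $n\geq 5$ and the moment map has an isolated extremum, then $M$ is diffeomorphic neither to a cubic hypersurface nor to an intersection of two quadrics.
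\end{enumerate}
\end{corollary}

Our starting point is an idea of S.~Anjos, M.~Barata, M.~Pinsonnault and A.~A.~Reis \cite[Section 4.4]{ABPR}. They compute Seidel elements inside an explicitly known quantum ring. They then recognize that a certain unit does not come from a circle action because its leading term is not the one which, by D.~McDuff and S.~Tolman \cite{MT}, an extremal fixed component would produce. We make the same comparison for the equivariant lift of the Seidel element, known as the shift operator. We show that the ordinary quantum differential equation of $X$ determines this operator for any hypothetical action, in terms of the critical values of the moment map and the dimensions of the fixed components. Its leading term then prescribes a normal weight of negative multiplicity, or a normal bundle with impossible Chern classes.

Three other ideas should be credited. H.~Iritani \cite{Iri} used shift operators to obtain the quantum differential equation of a toric manifold from its fixed point data, and we argue in the opposite direction. The passage from a hypergeometric equation to a difference module of rank one is the algebraic Mellin transform of F.~Loeser and C.~Sabbah \cite{LS}, and Proposition~\ref{formula} is an elementary case of the Ore--Sato description of such modules. Finally, our last step imitates a familiar argument for linear actions. If a form of degree $d$ is invariant and defines a smooth hypersurface, then a coordinate of weight $k$ must be accompanied by one of weight $-(d-1)k$, and taking $|k|$ maximal gives $d\leq 2$.

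{\it Organization of the paper}.
Section 2 collects what we need about circle actions and the equivariant Seidel map. In Section 3 we attach a rank to the quantum differential equation and show that it is at most one for Fano complete intersections. In Section 4 we compute the Seidel map of a circle action when this rank is one, and we prove the results stated above. Section 5 lists some questions that remain open. The proofs of two algebraic lemmas are given in Appendices~\ref{appA} and~\ref{appB}.

\section{Background}

Cohomology has complex coefficients, and $\Hev$ denotes its even part.

\subsection{Hamiltonian circle actions and equivariant cohomology}\label{actions}

Consider a nontrivial Hamiltonian circle action on a closed connected symplectic manifold $(M,\omega)$ of dimension $2n$. We do not require the action to be effective. Write $H^*(BS^1)=\C[\lambda]$ and $V=\Hev_{S^1}(M)$. By \cite{AB,Kir}, $V$ is a free $\C[\lambda]$-module with $V/\lambda V=\Hev(M)$, and restriction to the fixed components
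\begin{equation}\label{loc}
V\longrightarrow \bigoplus_F \Hev(F)[\lambda]
\end{equation}
is injective with finite dimensional cokernel.

Let $w(F)$ be the sum of the weights on the normal bundle of $F$. There is exactly one fixed component $F_+$ whose normal weights are all positive, and exactly one, $F_-$, whose normal weights are all negative. We choose the sign of the moment map $\Phi$ so that $F_+$ is its maximum. The equivariant extensions of $[\omega]$ and $c_1$ restrict to a point of $F$ as $\Phi(F)\lambda$ and $w(F)\lambda$. Therefore, if $c_1=\kappa[\omega]$ with $\kappa\in\R$, then $w(F)-\kappa\Phi(F)$ does not depend on $F$. Since $w(F_+)>0>w(F_-)$, we recover the fact \cite{Ono} that
\begin{equation}\label{positive}
\kappa>0 .
\end{equation}

Assume from now on that $M$ is monotone, with minimal Chern number $r$. Put $h=c_1/r$ and $\hat h=c_1^{S^1}/r$. Then
\[
\hat h|_F=h+k_F\lambda,\qquad k_F=w(F)/r ,
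\]
where we also write $h$ for $h|_F$. We call $k_F$ the \emph{level} of $F$. After replacing the action by its $r$-fold iterate, \emph{we always assume that all levels are integers}. The largest level is $k:=k_{F_+}>0$, and the smallest one is $k_{F_-}<0$. We denote the equivariant Chern roots of the normal bundle of $F_+$ by $\xi_i+w_i\lambda$, so that the weights $w_i$ are positive integers with $\sum_i w_i=rk$.

\subsection{Quantum cohomology and the equivariant Seidel map}\label{seidel}

Let $q$ be a variable of degree $2r$, and give a sphere in class $A$ the weight $q^{c_1(A)/r}$. The small equivariant quantum product $*$ is a graded $\C[\lambda,q]$-bilinear product on $V[q]$. It reduces to the equivariant cup product at $q=0$ and to the ordinary quantum product at $\lambda=0$.

The Seidel element of the action \cite{Sei} counts holomorphic sections of the bundle $M\times_{S^1}S^3\to S^2$. A two-torus acts on this bundle, with one factor acting on $M$ and the other rotating the base. Let $z$, of degree $2$, be the equivariant parameter of the second factor. The equivariant count of sections, with one marked point in each of the two invariant fibers, gives a lift of multiplication by the Seidel element. We normalize it by giving the weight $q^{-k}$ to the constant section through a point of $F_+$. The following statement contains all that we use about it.

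\begin{theorem}[\cite{Iri,LJ1,LJ2,MT}]\label{shift}
In the situation of Section~\ref{actions}, the equivariant Seidel map is a $\C[z,q^{\pm1}]$-linear bijection $\Ss$ of $V[z,q^{\pm1}]$ with the following properties.
\begin{enumerate}
\item[(S1)] $\Ss$ preserves degrees, and $\Ss(\lambda x)=(\lambda-z)\,\Ss(x)$.
\item[(S2)] $\Ss$ commutes with the operator $zq\,\partial_q+\hat h\,*$.
\item[(S3)] $q^k\Ss$ maps $V[z,q]$ to itself. If $x\in V[z,q]$ restricts to $f(\lambda,z)$ on $F_+$ at $q=0$, then $q^k\Ss(x)$ restricts there to
\[
f(\lambda-z,z)\,\prod_i\ \prod_{c=0}^{w_i-1}(\xi_i+w_i\lambda-cz).
\]
\end{enumerate}
\end{theorem}

These operators were introduced in algebraic geometry in \cite{OP,BMO}. Our conventions are those of \cite{Iri}, where the operator is $q^k\Ss$ and the statements are Theorem 3.14 and Corollaries 3.15 and 3.16, combined with the divisor equation of Remark 3.12. For closed monotone symplectic manifolds, the construction and the relation (S2) are due to T.~Liebenschutz-Jones \cite{LJ1,LJ2}; see also \cite[Section 3]{Cai} for Iritani's operators in the symplectic category. The inverse of $\Ss$ is the map associated with the inverse action.

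Property (S3) is the leading term computation of \cite[Section 3]{MT}, carried out equivariantly, and we recall how it arises. For an invariant almost complex structure, the stable sections of least area are the constant sections through points of $F_+$. Their moduli space is a copy of $F_+$. It is cleanly cut out, with obstruction bundle $\bigoplus_i L_i\otimes H^1(\CP^1,\mathcal O(-w_i))$, where $\bigoplus_i L_i$ is a formal splitting of the normal bundle. The Euler class of the obstruction bundle gives the factors with $1\leq c\leq w_i-1$. Pushing forward to $M$ and restricting back to $F_+$ gives the factors with $c=0$.

\section{The quantum differential equation of a complete intersection}\label{QDE}

No circle action appears in this section. Let $M$ be monotone with minimal Chern number $r$, and fix $a\in\C$. On $N_0=\Hev(M)[q^{\pm1}]$ consider the operator
\[
s=q\,\partial_q+h*{}+aq .
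\]
The constant $a$ is needed only for complete intersections with $r=1$. We regard $N_0$ as a $\C[s]$-module. For every polynomial $f$ we have
\begin{equation}\label{comm}
q\,f(s)=f(s-1)\,q .
\end{equation}
Hence $q$ induces a bijection of $\C(s)\otimes_{\C[s]}N_0$ which satisfies \eqref{comm} for all rational functions $f$.

\begin{definition}
The \emph{Mellin rank} of $M$ is $\rho_a(M)=\dim_{\C(s)}\big(\C(s)\otimes_{\C[s]}N_0\big)$.
\end{definition}

Let $X$ be a Fano complete intersection of dimension $n\geq2$. Then $r=n+1-\sum_i(d_i-1)$ and $h$ is the hyperplane class. Put $a=\prod_i d_i!$ if $r=1$, and $a=0$ otherwise.

\begin{proposition}\label{CI}
With this choice of $a$ we have $\rho_a(X)\leq 1$.
\end{proposition}

\begin{proof}
Write $\Hev(X)=H_{\rm amb}\oplus H_{\rm prim}$, where $H_{\rm amb}$ is spanned by $1,h,\dots,h^n$ and $H_{\rm prim}\subset H^n(X)$ is its orthogonal complement. The operator $h*$ preserves $H_{\rm amb}[q]$ (see \cite[Section 2]{Iri2}). As it is self-adjoint, it also preserves $H_{\rm prim}[q]$. We treat the two summands separately.

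By Givental's theorem \cite[Sections 9 and 10]{Giv}, the following relation holds in $N_0$:
\[
s^{n+1}\cdot 1=q\,D(s)\cdot 1,\qquad D(s)=\prod_i d_i\prod_{l=1}^{d_i-1}(d_is+l).
\]
By \eqref{comm}, the subspace $\C(s)\cdot 1$, which has dimension at most one, is preserved by $q$ and therefore also by $q^{-1}$. For $i\leq n$, the element $s^i\cdot 1$ is $h^i$ plus a $\C[q]$-combination of lower powers of $h$. So these elements generate $H_{\rm amb}[q^{\pm1}]$ over $\C[q^{\pm1}]$, and this summand has rank at most one.

If $r\geq 2$, then $h*$ vanishes on $H_{\rm prim}$ for reasons of degree. If $r=1$, then $h*{}+aq$ acts on $H_{\rm prim}$ as $qT$ for some constant matrix $T$. We claim that $T$ is nilpotent. Set $q=1$ and $C=\prod_i d_i^{d_i}$. By \cite[Section 10]{Giv},
\[
(h+a)^{*(n+1)}=C\,(h+a)^{*n}.
\]
Thus the only eigenvalues of $h*$ are $-a$ and $C-a$, and both occur on $H_{\rm amb}$, where $1$ is a cyclic vector. The spectral radius of $c_1*$ on $\Hev(X)$ is an eigenvalue of multiplicity one. This is part of Conjecture $\mathcal O$, proved for Fano complete intersections in \cite{Ke} (see \cite{HKLY} for $n=2$). Hence $C-a$ does not occur on $H_{\rm prim}$, which proves the claim.

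In both cases $H_{\rm prim}[q^{\pm1}]$ has a finite filtration on whose quotients $s$ acts as $q\,\partial_q$. It is therefore a torsion $\C[s]$-module.
\end{proof}

The next lemma is needed for Theorem~\ref{main2} but not for Theorem~\ref{main}. Let $\nu(M)$ be the number of nonzero eigenvalues of $c_1*$ on $\Hev(M)$ at $q=1$, counted with multiplicity.

\begin{lemma}\label{index}
For every monotone $M$ and every $j\in\Z$ we have
\[
\rho_0(M)=\frac{\nu(M)}{r}\leq \sum_{i\equiv j\bmod r}b_{2i}(M).
\]
\end{lemma}

\begin{proof}
Let $\sigma$ be an indeterminate. Then $\rho_0(M)$ is the dimension of the cokernel of $q\,\partial_q+h*{}-\sigma$ on $\C(\sigma)\otimes_\C N_0$. This operator is injective, as one sees from the lowest power of $q$. It is a connection on the multiplicative group, with a regular singularity at $0$. By the Euler--Poincar\'e formula \cite[Section 2.9]{Katz} (see also \cite{LS}), the dimension of its cokernel is its irregularity at $\infty$. The term $\sigma$ does not affect this irregularity.

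Put $q=t^r$ and rescale $H^{2i}(M)$ by $t^{-i}$. Then $r(q\,\partial_q+h*)$ becomes
\[
t\,\partial_t-\tfrac12\deg+\,t\,(c_1*)|_{q=1}.
\]
Z.~Chen \cite{Chen}, extending work of Pomerleano and Seidel, proved that for every closed monotone symplectic manifold this connection is of unramified exponential type at $t=\infty$. That is, it is formally a direct sum of regular singular connections twisted by $e^{ut}$, where $u$ runs over the eigenvalues of $c_1*$ and the rank of each summand is the multiplicity of $u$. So the irregularity is $\nu(M)$ in the variable $t$, and $\nu(M)/r$ in the variable $q$.

At $q=1$ the ring $\Hev(M)$ is graded by $\Z/r$, with $c_1$ in degree one. The summand on which $c_1*$ is invertible is graded, and $c_1*$ permutes its $r$ graded pieces cyclically. Each of them therefore has dimension $\nu(M)/r$.
\end{proof}

\section{The Seidel map of a circle action}

In this section $M$ is monotone and carries a circle action as in Section~\ref{actions}. We fix $a\in\C$ such that $\rho=\rho_a(M)$ is finite.

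\subsection{The equivariant quantum differential equation}\label{module}

Set $z=1$ in Theorem~\ref{shift}. On $N=V[q^{\pm1}]$ we then have the operators $\lambda$, $q$, $\Ss$ and
\[
s=q\,\partial_q+\hat h*{}+aq .
\]
The quotient $N/\lambda N$ is the module $N_0$ of Section~\ref{QDE}. Consider the principal ideal domain $R=\C(s)[\lambda]$ and the $R$-modules
\[
\cL=\C(s)\otimes_{\C[s]}V[q]\ \subset\ \cN=\C(s)\otimes_{\C[s]}N .
\]
The maps $q$ and $\Ss$ induce commuting bijections of $\cN$, and for $f\in R$ we have
\begin{equation}\label{semi}
q\,f(s,\lambda)=f(s-1,\lambda)\,q,\qquad \Ss\, f(s,\lambda)=f(s,\lambda-1)\,\Ss .
\end{equation}
Both $q$ and $q^k\Ss$ preserve $\cL$.

\begin{lemma}\label{quotient}
Setting $q=0$ and restricting to the fixed point set gives an isomorphism
\[
\cL/q\cL\ \cong\bigoplus_{F:\ k_F\neq 0}\Hev(F)\otimes\C(\lambda),
\]
where $s$ acts on the summand of $F$ as multiplication by $h+k_F\lambda$. Moreover, for every $y\in\C$, the element $\lambda-y$ acts bijectively on $\cN/\cL$.
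\end{lemma}

\begin{proof}
We have $\cL/q\cL=\C(s)\otimes_{\C[s]}V$, where $s$ acts as the cup product with $\hat h$. The cokernel of \eqref{loc} is finite dimensional, so \eqref{loc} becomes an isomorphism after tensoring with $\C(s)$. If $k_F=0$, then $s$ is nilpotent on $\Hev(F)[\lambda]$ and this summand disappears. If $k_F\neq0$, then inverting the nonzero polynomials in $h+k_F\lambda$ is the same as inverting the nonzero polynomials in $\lambda$, because $h$ is nilpotent. This proves the first statement.

The module $\cN$ is the union of the submodules $q^{-l}\cL$. By the first statement and \eqref{semi}, each element of $\cN/\cL$ is annihilated by a product of factors $s+l-k_F\lambda$ with $l\in\Z$. These factors are coprime to $\lambda-y$ in $R$.
\end{proof}

The following lemma is the place where we use that $\Ss$ preserves degrees. We postpone its proof to Appendix~\ref{appB}.

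\begin{lemma}\label{fg}
The $R$-module $\cL$ is finitely generated.
\end{lemma}

\begin{proposition}\label{free}
The $R$-module $\cL$ is free of rank $\rho$, and $\rho\geq 1$.
\end{proposition}

\begin{proof}
The torsion submodule of $\cL$ has finite dimension over $\C(s)$. The map $q$ acts on it injectively and semilinearly, hence bijectively. Let $p\in R$ be the generator of its annihilator which is monic in $\lambda$. By \eqref{semi} we have $p(s-1,\lambda)=p(s,\lambda)$, so $p\in\C[\lambda]$.

By Lemma~\ref{quotient}, a number $y\in\C$ is a root of $p$ if and only if $\lambda-y$ has a nonzero kernel on $\cN$. The bijection $\Ss$ carries this kernel to the kernel of $\lambda-y-1$. Thus the finite set of roots of $p$ is invariant under $y\mapsto y+1$, and so it is empty. Hence $\cL$ is free.

By Lemma~\ref{quotient} again, $\cL/\lambda\cL=\cN/\lambda\cN=\C(s)\otimes_{\C[s]}N_0$, so the rank is $\rho$. Finally, $\cL/q\cL\neq0$ because $k\neq 0$.
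\end{proof}

\subsection{Computing the Seidel map in rank one}\label{rankone}

Assume now that $\rho=1$, and let $v$ be a generator of $\cL$. Write $qv=A(s,\lambda)v$ with $A\in R$. Then $\cL/q\cL\cong R/(A)$ is a cyclic $R$-module.

We compare this with Lemma~\ref{quotient}. For $j\neq 0$, the quotient of $\cL/q\cL$ by $s-j\lambda$ has dimension
\[
\sum_{F:\ k_F=j}\dim \Hev(F)/(h)
\]
over $\C(s)$, and this dimension is at most one. It follows that a nonzero level $j$ contains at most one fixed component $F$, and that
\begin{equation}\label{trunc}
\Hev(F)=\C[h]/(h^{\mu_j}),\qquad \mu_j=\tfrac12\dim F+1 .
\end{equation}
We put $\mu_j=0$ if $j$ is not a level, and also if $j=0$. Then
\begin{equation}\label{A}
A(s,\lambda)=B(s)\prod_j(s-j\lambda)^{\mu_j}\qquad\text{for some nonzero } B\in\C(s).
\end{equation}
The inverse action gives the same module with $\lambda$ replaced by $-\lambda$. For that action we may therefore keep $B$ and replace $\mu_j$ by $\mu_{-j}$.

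We write $(x)_w=x(x-1)\cdots(x-w+1)$, with $(x)_0=1$.

\begin{proposition}\label{formula}
There is a nonzero constant $g$ such that $q^k\Ss(v)=g\,G(s,\lambda)\,v$, where
\[
G(s,\lambda)=\prod_{c=0}^{k-1}B(s-c)\ \prod_j\big((s-j\lambda)_{k-j}\big)^{\mu_j}.
\]
\end{proposition}

\begin{proof}
Write $q^k\Ss(v)=G'v$ with $G'\in R$. Since $q$ and $q^k\Ss$ commute, \eqref{semi} gives
\[
A(s-k,\lambda-1)\,G'(s,\lambda)=G'(s-1,\lambda)\,A(s,\lambda).
\]
The function $G$ satisfies the same equation, because
\[
\frac{G(s,\lambda)}{G(s-1,\lambda)}=\frac{B(s)}{B(s-k)}\prod_j\Big(\frac{s-j\lambda}{s-j\lambda-k+j}\Big)^{\mu_j}=\frac{A(s,\lambda)}{A(s-k,\lambda-1)} .
\]
Hence $G'/G$ is invariant under $s\mapsto s-1$, so it is a rational function $g(\lambda)$ with complex coefficients.

Let $y\in\C$. The map $q^k\Ss$ induces a bijection from $\cN/(\lambda-y+1)\cN$ to $\cN/(\lambda-y)\cN$. By Lemma~\ref{quotient}, the image of $v$ is a basis of each of these spaces. Therefore $G'(s,y)\neq0$. We also have $G(s,y)\neq0$. Thus $g$ has no zeros and no poles in $\C$, so it is a nonzero constant.
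\end{proof}

We now compare this formula with the leading term (S3). For $x\in\C/\Z$ put
\[
\beta(x)=\sum_{y\in x}\ord_y B ,
\]
where the sum runs over all complex numbers $y$ representing $x$.

\begin{proposition}\label{weights}
We have
\begin{equation}\label{degree}
r=\deg B+\sum_j\mu_j .
\end{equation}
Moreover, for every $x\in\C/\Z$ and every integer $l\geq0$ the following identity holds in $\Hev(F_+)$, with all zeroth powers equal to $1$:
\begin{equation}\label{master}
\sum_{i:\ w_ix=0}\Big(\frac{\xi_i}{w_i}\Big)^l=\beta(kx)\Big(\frac hk\Big)^l+\sum_{j<k:\ (k-j)x=0}\mu_j\Big(\frac{h}{k-j}\Big)^l .
\end{equation}
\end{proposition}

\begin{proof}
Let $\pi:\cL\to \Hev(F_+)\otimes\C(\lambda)$ be the surjection given by Lemma~\ref{quotient}. Since $v$ generates $\cL$, the element $u=\pi(v)$ is a unit. Put $\Delta=\prod_i(\xi_i+w_i\lambda)_{w_i}$. By (S3),
\[
\pi(q^k\Ss\,\eta)(\lambda)=\Delta\cdot\pi(\eta)(\lambda-1)
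\]
for $\eta\in V[q]$. This identity extends to all $\eta\in\cL$, because replacing $\eta$ by $f(s)\eta$ multiplies both sides by $f(h+k\lambda-k)$. Taking $\eta=v$ and using Proposition~\ref{formula}, we obtain
\begin{equation}\label{gamma}
\frac{u(\lambda-1)}{u(\lambda)}\ \prod_i(\xi_i+w_i\lambda)_{w_i}
=g\prod_{c=0}^{k-1}B(h+k\lambda-c)\ \prod_{j<k}\Big(\big(h+(k-j)\lambda\big)_{k-j}\Big)^{\mu_j}.
\end{equation}

Restrict \eqref{gamma} to a point of $F_+$ and compare degrees in $\lambda$. If $r'$ denotes the right hand side of \eqref{degree}, we find $rk=r'k-\sum_j j\mu_j$. The same equation for the inverse action is $r|k_{F_-}|=r'|k_{F_-}|+\sum_j j\mu_j$. Adding the two equations gives $r=r'$.

To prove \eqref{master}, we use the splitting principle to regard the $\xi_i$ as nilpotent elements of a finite dimensional commutative algebra $\mathcal A$ containing $\Hev(F_+)$. For a unit $f$ of $\mathcal A\otimes\C(\lambda)$, define
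\[
\Res_{x,l}(f)=(-1)^l\sum_{y\in x}\Big(\text{coefficient of }(\lambda-y)^{-l-1}\text{ in }\frac{\partial_\lambda f}{f}\Big)\in\mathcal A .
\]
This map takes products to sums. It vanishes on constants and on $u(\lambda-1)/u(\lambda)$. If $\xi$ is nilpotent, its value on $\lambda-y+\xi$ is $\xi^l$ when $y\in x$, and $0$ otherwise. Consequently, for $w>0$, its value on $(\xi+w\lambda)_w$ is $(\xi/w)^l$ when $wx=0$, and $0$ otherwise. Factoring $B$ into linear terms, we see in the same way that its value on $\prod_{c=0}^{k-1}B(h+k\lambda-c)$ is $\beta(kx)(h/k)^l$. Applying $\Res_{x,l}$ to \eqref{gamma} gives \eqref{master}.
\end{proof}

We need one more fact about $B$, which involves only the non-equivariant equation. It is proved in Appendix~\ref{appA}.

\begin{lemma}\label{sign}
If $x\neq 0$ in $\C/\Z$, then $\beta(x)\leq0$.
\end{lemma}

\subsection{The normal bundle of an extremal fixed component}

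\begin{proposition}\label{key}
If $\rho=1$, then $r=n+1$ or $r=n$.
\end{proposition}

\begin{proof}
After inverting the action if necessary, we may assume that $|j|\leq k$ for every level $j$, and that $\mu_{-k}\leq\mu_k$. Then $0<k-j\leq 2k$ in every nonzero term of the last sum in \eqref{master}. So this sum vanishes whenever the order of $x$ in $\C/\Z$ is infinite or greater than $2k$.

We first show that $\beta$ vanishes outside $\{0,\frac12\}$. Let $x'\in\C/\Z$ have order $o$, with $3\leq o\leq\infty$. There is an element $x$ of order $ko$ such that $kx=x'$. For finite $o$ this follows from the surjectivity of $(\Z/ko)^\times\to(\Z/o)^\times$. With $l=0$, equation \eqref{master} reads
\[
\#\{i : w_ix=0\}=\beta(x').
\]
By Lemma~\ref{sign} we get $\beta(x')=0$.

Put $e=-\beta(\frac12)\geq0$, so that $\deg B=\beta(0)-e$. By \eqref{trunc}, the normal bundle of $F_+$ has rank $n+1-\mu_k$. Hence \eqref{master} with $x=0$ and $l=0$ gives $n+1=\beta(0)+\sum_j\mu_j$. Together with \eqref{degree} this yields
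\[
r=n+1-e .
\]
It remains to prove that $e\leq1$.

If $w>2k$ and $x=1/w$, then $kx\notin\{0,\frac12\}$, so the right hand side of \eqref{master} vanishes. Thus no weight $w_i$ exceeds $2k$. Now take $x=1/(2k)$ and write $\mu=\mu_{-k}$. Equation \eqref{master} becomes
\[
\sum_{i:\ w_i=2k}\xi_i^l=\mu\, h^l-e\,(2h)^l\qquad\text{for all } l\geq0 .
\]
Let $E$ be the summand of weight $2k$ in the normal bundle of $F_+$. We have shown that $E$ has rank $\mu-e$ and, by Newton's identities, that
\[
c(E)\,(1+2h)^e=(1+h)^{\mu}\qquad\text{in } \Hev(F_+)=\C[h]/(h^{\mu_k}).
\]

Suppose that $e\geq 2$. Then $\mu\geq2$, and $c(E)=C(h)$ for a polynomial $C$ of degree at most $\mu-e$. The polynomial $(1+t)^\mu-C(t)(1+2t)^e$ has degree at most $\mu$. It is divisible by $t^{\mu}$, because $\mu\leq\mu_k$. So it equals $\varepsilon t^\mu$ for some constant $\varepsilon$. It follows that the function $(1+1/t)^\mu-\varepsilon$ has a multiple zero at $t=-\frac12$. But its derivative there is $4\mu(-1)^\mu\neq0$, which is a contradiction.
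\end{proof}

We now prove Theorem~\ref{main}.

\begin{proof}
The groups $SU(n+1)$ and $SO(n+2)$ act symplectically on $\CP^n$ and on the Fermat quadric. Conversely, suppose that $(X,\omega)$ has a nontrivial symplectic circle action. The action is Hamiltonian because $X$ is simply connected. The first Chern class of $X$ is $n+1-\sum_i(d_i-1)$ times the hyperplane class, so $X$ is Fano by \eqref{positive}.

With $a$ as in Proposition~\ref{CI}, Propositions~\ref{CI} and~\ref{free} give $\rho_a(X)=1$. By Proposition~\ref{key} we have $r\geq n$, that is, $\sum_i(d_i-1)\leq1$. Hence $X$ is a projective space or a quadric. The last assertion holds because a compact Lie group of positive dimension contains a circle.
\end{proof}

Next we prove Theorem~\ref{main2}.

\begin{proof}
The rank $\rho_0(M)$ is finite by Lemma~\ref{index}. Since $r\notin\{n,n+1\}$, Propositions~\ref{free} and~\ref{key} give $\rho_0(M)\geq2$. Both assertions now follow from Lemma~\ref{index}.
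\end{proof}

Finally we prove Corollary~\ref{cor}.

\begin{proof}
If $b_2(M)=1$, then $M$ is monotone by \eqref{positive}. In part (1), if $r\notin\{n,n+1\}$, summing the inequalities of Theorem~\ref{main2} over the residues $j$ gives $n+1\geq 2r$.

For part (2), suppose that $M$ is diffeomorphic to a cubic or to an intersection of two quadrics $X$. The complex manifold $X$ has first Chern class $(n-1)h$, where $h$ generates $H^2(X;\Z)$. Since $X$ is simply connected, $c_1(M,\omega)=\pm rh$, and the second Stiefel--Whitney class shows that $l=(r-n+1)/2$ is an integer. The Todd class is $e^{c_1/2}\hat A$, and $\hat A$ depends only on the smooth structure. Therefore the Todd genus of $(M,\omega)$ is $\pm\chi(X,\mathcal O(l))$.

On the other hand, the Todd genus of $(M,\omega)$ equals that of an extremal fixed component \cite{Fel}, so it is $1$. We have $l>-(n-1)$. In this range $\chi(X,\mathcal O(l))$ vanishes for $l<0$ and is greater than $1$ for $l>0$. Hence $l=0$ and $r=n-1$. Since $n\geq5$, Theorem~\ref{main2} with $j=2$ gives $b_4(X)\geq2$. This contradicts the Lefschetz hyperplane theorem.
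\end{proof}

\section{Further Questions}

Theorem~\ref{main} concerns the K\"ahler form. For an arbitrary symplectic form on the same smooth manifold the quantum product is unknown, and we have proved only the partial result in Corollary~\ref{cor}. The general case, like the problem for smooth actions studied in \cite{DW}, is not settled here.

\begin{question}
Can a complete intersection of dimension $n\geq4$ and degree at least three carry some other symplectic form which admits a circle action?
\end{question}

Proposition~\ref{free} holds in every rank. Together with Lemmas~\ref{index} and~\ref{quotient}, it shows that a nonzero level of a circle action on a monotone manifold contains at most $\nu(M)/r$ fixed components. In rank two, however, the Seidel map is a matrix, and the argument of Proposition~\ref{formula} determines only its determinant.

\begin{question}
Which monotone symplectic manifolds of Mellin rank two admit a Hamiltonian circle action?
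\end{question}

\appendix

\section{A computation in the quantum differential module}\label{appA}

\begin{proof}[Proof of Lemma~\ref{sign}]
Let $v_0$ be the image of $v$ in $\C(s)\otimes_{\C[s]}N_0$, and put $A_0(s)=A(s,0)$. By \eqref{comm}, for $l\geq0$ we have
\[
q^lv_0=A_0(s)A_0(s-1)\cdots A_0(s-l+1)\,v_0 .
\]
By \eqref{A}, the functions $A_0$ and $B$ have the same order at every nonzero point. Choose a basis $\{\phi_\alpha\}$ of $\Hev(M)$, and write the image of $\phi_\alpha$ as $f_\alpha(s)v_0$. The $f_\alpha$ are not all zero, since the $\phi_\alpha$ generate $N_0$ over $\C[q^{\pm1}]$.

Suppose that $x\neq0$ and $\beta(x)>0$. Choose a representative $y$ of $x$ with real part so large that all zeros and poles of $A_0$ in $y+\Z$ belong to $y-\Z_{\geq0}$, and that every nonzero $f_\alpha$ has order $0$ at $y$. The image of $q^l\phi_\alpha$ is
\[
f_\alpha(s-l)\,A_0(s)\cdots A_0(s-l+1)\,v_0 .
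\]
For all sufficiently large $l$, say $l\geq l_0$, this coefficient is either zero or has order $\beta(x)>0$ at $y$. Thus every element of $q^{l_0}\Hev(M)[q]$ has a coefficient which vanishes at $y$.

On the other hand, $s-l$ acts on $q^l\Hev(M)[q]/q^{l+1}\Hev(M)[q]$ as the cup product with $h$, and $h^{n+1}=0$. Hence
\[
\prod_{l=0}^{l_0-1}(s-l)^{n+1}\,\phi_\alpha\ \in\ q^{l_0}\Hev(M)[q].
\]
If $f_\alpha\neq0$, the coefficient of this element does not vanish at $y$, because $y\notin\Z$. This is a contradiction.
\end{proof}

\section{Proof of Lemma~\ref{fg}}\label{appB}

We first establish a recursion at $\lambda=0$, and then use the Seidel map to extend it to all values of $\lambda$.

Choose a homogeneous basis $\{\phi_\alpha\}$ of $V$ over $\C[\lambda]$. The monomials $q^l\phi_\alpha$ form a $\C[\lambda]$-basis of $N$. Let $U$ be the $\C[\lambda]$-span of those of degree at most $0$. Equivalently, $U$ is the $\C[\lambda]$-span of the elements obtained by setting $z=1$ in the degree $0$ part of $V[z,q^{\pm1}]$. The second description and (S1) show that
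\[
\Ss(U)=U .
\]
The submodules $q^lU$ increase with $l$ and exhaust $N$. They are direct summands of $N$, and $q^{l+1}U/q^lU$ is finitely generated over $\C[\lambda]$. We also have $sU\subset qU$. For each $\alpha$, let $\psi_\alpha$ be the unique monomial $q^l\phi_\alpha$ which lies in $qU$ but not in $U$.

Let $U_0$ be the image of $U$ in $N_0$. In the finite dimensional space $\C(s)\otimes_{\C[s]}N_0$, the subspaces spanned by the $q^lU_0$ increase with $l$ and exhaust the whole space. They all have the same dimension, because $q$ is a semilinear bijection. So $U_0$ spans the whole space. Clearing denominators in the expressions for the finitely many $\psi_\alpha$, we find a nonzero $P\in\C[s]$ and an integer $I\geq\deg P$ such that
\begin{equation}\label{rec0}
P(s)\,qU_0\subset \sum_{i=0}^I s^iU_0\qquad\text{in } N_0 .
\end{equation}

We claim that the same inclusion holds in $N$:
\begin{equation}\label{rec}
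P(s)\,qU\subset W:=\sum_{i=0}^I s^iU .
\end{equation}
Both sides are contained in $q^{I+1}U$. Let $Q=q^{I+1}U/W$, and let $Y\subset Q$ be the image of $P(s)\,qU$. The $\C[\lambda]$-modules $Q$ and $Q/Y$ are finitely generated, because $U\subset W$. Since $\Ss$ commutes with $s$ and $q$ and $\Ss(U)=U$, it induces a bijection of each of them. This bijection carries the kernel of $\lambda-y$ to the kernel of $\lambda-y-1$. In a finitely generated module only finitely many of these kernels are nonzero, so they all vanish. Hence $Q$ and $Q/Y$ are free, and $Y$ is a direct summand of $Q$. By \eqref{rec0}, and because $q^{I+1}U$ is a direct summand of $N$, we have $Y\subset\lambda Q$. Therefore $Y=0$, which proves \eqref{rec}.

By \eqref{rec} we can write $P(s)\psi_\alpha=\sum_i s^iu_{\alpha,i}$ with $u_{\alpha,i}\in U$. Choose $l_0$ such that all the elements $q^{l_0}\psi_\alpha$ and $q^{l_0}u_{\alpha,i}$ lie in $V[q]$. For $l\geq l_0$, multiplication by $q^l$ gives
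\[
P(s-l)\,q^l\psi_\alpha=\sum_i(s-l)^i\,q^lu_{\alpha,i},\qquad q^lu_{\alpha,i}\in V[q]\cap q^lU .
\]
The $\C[\lambda]$-module $V[q]\cap q^{l+1}U$ is generated by $V[q]\cap q^lU$ and the $q^l\psi_\alpha$. So these two modules have the same $R$-span in $\cL$. By induction, $\cL$ is generated over $R$ by $V[q]\cap q^{l_0}U$, which is a finitely generated $\C[\lambda]$-module. \qed

\begin{thebibliography}{99}

\bibitem{ABPR} S.~Anjos, M.~Barata, M.~Pinsonnault and A.~A.~Reis, \emph{Loops in the fundamental group of $\Symp(\CP^2\#\,5\overline{\CP}{}^2,\omega)$ which are not represented by circle actions}, Canad. J. Math. \textbf{75} (2023).

\bibitem{AB} M.~F.~Atiyah and R.~Bott, \emph{The moment map and equivariant cohomology}, Topology \textbf{23} (1984).

\bibitem{Ben} O.~Benoist, \emph{S\'eparation et propri\'et\'e de Deligne--Mumford des champs de modules d'intersections compl\`etes lisses}, J. London Math. Soc. \textbf{87} (2013).

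\bibitem{BMO} A.~Braverman, D.~Maulik and A.~Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. \textbf{227} (2011).

\bibitem{Cai} J.~Cai, \emph{The quartic threefold is symplectically irrational}, arXiv:2605.29143.

\bibitem{Chen} Z.~Chen, \emph{On the exponential type conjecture}, arXiv:2409.03922.

\bibitem{DW} A.~Dessai and M.~Wiemeler, \emph{Complete intersections with $S^1$-action}, Transform. Groups \textbf{22} (2017).

\bibitem{Fel} K.~E.~Feldman, \emph{Hirzebruch genus of a manifold supporting a Hamiltonian circle action}, Russian Math. Surveys \textbf{56} (2001).

\bibitem{Giv} A.~Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996), no.~13.

\bibitem{HKLY} J.~Hu, H.-Z.~Ke, C.~Li and T.~Yang, \emph{Gamma conjecture I for del Pezzo surfaces}, Adv. Math. \textbf{386} (2021).

\bibitem{Iri2} H.~Iritani, \emph{Quantum cohomology and periods}, Ann. Inst. Fourier \textbf{61} (2011).

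\bibitem{Iri} H.~Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. \textbf{21} (2017); arXiv:1411.6840.

\bibitem{Kar} Y.~Karshon, \emph{Periodic Hamiltonian flows on four dimensional manifolds}, Mem. Amer. Math. Soc. \textbf{141} (1999), no.~672.

\bibitem{Katz} N.~M.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. \textbf{124}, Princeton Univ. Press, 1990.

\bibitem{Ke} H.-Z.~Ke, \emph{On Conjecture $\mathcal O$ for projective complete intersections}, Int. Math. Res. Not. (2024).

\bibitem{Kir} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Math. Notes \textbf{31}, Princeton Univ. Press, 1984.

\bibitem{LJ1} T.~Liebenschutz-Jones, \emph{An intertwining relation for equivariant Seidel maps}, arXiv:2010.03342.

\bibitem{LJ2} T.~Liebenschutz-Jones, \emph{Shift operators and connections on equivariant symplectic cohomology}, arXiv:2104.01891.

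\bibitem{Lin} N.~Lindsay, \emph{Hamiltonian circle actions on complete intersections}, Bull. London Math. Soc. \textbf{54} (2022).

\bibitem{LS} F.~Loeser and C.~Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. \textbf{66} (1991).

\bibitem{MM} H.~Matsumura and P.~Monsky, \emph{On the automorphisms of hypersurfaces}, J. Math. Kyoto Univ. \textbf{3} (1964).

\bibitem{MT} D.~McDuff and S.~Tolman, \emph{Topological properties of Hamiltonian circle actions}, Int. Math. Res. Pap. (2006), Art. ID 72826.

\bibitem{OP} A.~Okounkov and R.~Pandharipande, \emph{The quantum differential equation of the Hilbert scheme of points in the plane}, Transform. Groups \textbf{15} (2010).

\bibitem{Ono} K.~Ono, \emph{Obstruction to circle group actions preserving symplectic structure}, Hokkaido Math. J. \textbf{21} (1992).

\bibitem{Sei} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. \textbf{7} (1997).

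\bibitem{Tol} S.~Tolman, \emph{On a symplectic generalization of Petrie's conjecture}, Trans. Amer. Math. Soc. \textbf{362} (2010).

\end{thebibliography}

\end{document}
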